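\documentclass[11pt]{article}
\usepackage[margin=1in]{geometry}
\usepackage{amsmath,amssymb,amsthm}
\newtheorem{theorem}{Theorem}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{proposition}[theorem]{Proposition}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\DeclareMathOperator{\poly}{poly}
\DeclareMathOperator{\Out}{Out}
\DeclareMathOperator{\In}{In}

\title{Deterministic Dynamic Edge Coloring with $\Delta+\epsilon\alpha$ Colors,\\
and with $\Delta$ Colors in Sparse Graphs}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
Bhattacharya, Costa, Panski and Solomon showed that a $(\Delta+(4+\epsilon)\alpha)$-edge coloring of a dynamic graph with maximum degree $\Delta$ and arboricity $\alpha$ can be maintained deterministically in polylogarithmic amortized update time.

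We reduce the number of colors to $\Delta+\lceil\epsilon\alpha\rceil$, and to the optimal value $\Delta$ whenever $\Delta\ge C\alpha$ for an absolute constant $C$. Our algorithms are deterministic and have $\poly(\log n,1/\epsilon)$ amortized update time. In particular, we maintain a $\lceil(1+\epsilon)\Delta\rceil$-edge coloring of an arbitrary graph within this time bound. The previous deterministic bound for that problem was $2^{\tilde O(\sqrt{\log n})}$.
\end{abstract}

\section{Introduction}

Let $G=(V,E)$ be a simple graph with $n$ nodes and maximum degree $\Delta$. A \emph{$q$-edge coloring} of $G$ is a map $\chi:E\to[q]$ under which edges that share an endpoint get different colors. At least $\Delta$ colors are needed, and by Vizing's theorem~\cite{Viz} $\Delta+1$ colors suffice. We study how close to these values one can stay while the graph changes.

\medskip\noindent\textbf{Dynamic Edge Coloring.}
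A dynamic algorithm must keep a coloring of $G$ under edge insertions and deletions, ideally in $\tilde O(1)$ time per update.\footnote{In our bounds, $\tilde O(\cdot)$ suppresses factors polylogarithmic in $n$.} This is possible deterministically with $2\Delta-1$ colors~\cite{BCHN}. With $(1+\epsilon)\Delta$ colors, randomized algorithms achieve polylogarithmic update time~\cite{DHZ,Chr23}, and even constant expected time against an oblivious adversary when $\Delta$ is large enough~\cite{Nibble,GP26}. The best deterministic bound for $(1+\epsilon)\Delta$ colors is Christiansen's $2^{\tilde O(\sqrt{\log n})}$, for fixed $\epsilon$~\cite{Chr24}.

Smaller palettes are known for sparse graphs. The \emph{arboricity} of $G$ is
\[
\alpha=\max_{S\subseteq V,\ |S|\ge2}\left\lceil\frac{|E(G[S])|}{|S|-1}\right\rceil .
\]
Bhattacharya, Costa, Panski and Solomon~\cite{BCPS} maintain a $(\Delta+(4+\epsilon)\alpha)$-edge coloring deterministically in $\tilde O(1)$ amortized time. Christiansen, Rotenberg and Vlieghe~\cite{CRV} independently obtained $\Delta+O(\alpha)$ colors. Sadeh and Kaplan~\cite{SK} use $\Delta+(2+\epsilon)\alpha-1$ colors and recolor $O(\log n/\epsilon)$ edges per insertion, but their update time is $O(|E|)$. For forests, Kaplan, Naori and Sadeh~\cite{KNS} maintain a $\Delta$-edge coloring ($\Delta\ge3$) in $O(\log n)$ expected time against an oblivious adversary, and deterministically with $2^{O(\sqrt{\log n})}$ recolorings per update. These results leave the following question.

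\begin{center}
\fbox{\parbox{0.9\linewidth}{Does $\tilde O(1)$ update time require $\Omega(\alpha)$ extra colors? In a sparse graph, does it require any extra colors at all?}}
\end{center}

\subsection{Our Contribution}

We answer both parts in the negative. In the next three theorems, $\epsilon\in(0,1]$, the integers $\Delta$ and $\alpha$ are given upper bounds that hold at all times, and the coloring is stored explicitly. Thus each time bound also bounds the amortized \emph{recourse}, that is, the number of color changes.

\begin{theorem}\label{thm:main}
There is a deterministic algorithm that maintains a $(\Delta+\lceil\epsilon\alpha\rceil)$-edge coloring of a dynamic graph with maximum degree at most $\Delta$ and arboricity at most $\alpha$, in $\poly(\log n,1/\epsilon)$ amortized update time.
\end{theorem}

Taking $\epsilon=1/\alpha$ gives $\Delta+1$ colors in $\tilde O(1)$ time for all graphs of polylogarithmic arboricity, including planar graphs. Theorem~\ref{thm:main} combines two results. The first removes the additive term in sparse graphs, and needs no bound on the degrees.

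\begin{theorem}\label{thm:exact}
There are an absolute constant $C$ and a deterministic algorithm that maintains an edge coloring $\chi$ of a dynamic graph with arboricity at most $\alpha$, in $\tilde O(1)$ amortized update time, such that
\[
\chi(uv)\le\max\{\deg(u),\deg(v),C\alpha\}\qquad\text{for every edge }uv .
\]
In particular, the coloring is optimal whenever the current maximum degree is at least $C\alpha$.
\end{theorem}

The threshold $C\alpha$ is best possible up to the value of $C$, because $K_{2k+1}$ has $\Delta=2k$ and $\alpha=k+1$ and needs $\Delta+1$ colors. The update time cannot be made constant, because $\Delta$-edge coloring of forests requires $\Omega(\log_\Delta n)$ amortized recourse~\cite{KNS}. The second result covers all graphs.

\begin{theorem}\label{thm:general}
There is a deterministic algorithm that maintains a $(\Delta+\lceil\epsilon\Delta\rceil)$-edge coloring of a dynamic graph with maximum degree at most $\Delta$, in $\poly(\log n,1/\epsilon)$ amortized update time.
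\end{theorem}

To our knowledge, this is the first deterministic algorithm with polylogarithmic update time that improves on $2\Delta-1$ colors in general graphs. In the static setting, near-linear time algorithms were given by Elkin and Khuzman~\cite{EK} for $\Delta+\epsilon\alpha$ colors, and by Kowalik~\cite{Kow} for $\Delta$ colors in graphs of bounded arboricity and large enough $\Delta$.

We can also follow the current maximum degree $\Delta_t$ and arboricity $\alpha_t$, with no bounds given.

\begin{corollary}\label{cor:adaptive}
There is a deterministic algorithm with $\poly(\log n,1/\epsilon)$ amortized update time that stores $O(\log n/\epsilon)$ colorings and a pointer to one of them. At each time $t$, the indicated one is a $(\Delta_t+\lceil\epsilon\alpha_t\rceil)$-edge coloring of the current graph, and it is a $\Delta_t$-edge coloring if $\Delta_t\ge22C\alpha_t$.
\end{corollary}

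\noindent\textbf{Limitations.}
In Corollary~\ref{cor:adaptive}, the color of an edge can be read in $O(\log n)$ time, but moving the pointer may change many colors. The algorithm of~\cite{BCPS} follows $\Delta_t$ and $\alpha_t$ with small recourse, and we do not obtain this. Our constant $C$ and our exponents are large, and we have not optimized them. Finally, \cite{BCPS} asks whether $\Delta+O(\Delta^{1-\mu})$ colors can be maintained in $\tilde O(1)$ time for a constant $\mu>0$, and proves this for $\alpha=O(\Delta^{1-\mu})$. Theorem~\ref{thm:exact} extends the range to $\alpha\le\Delta/C$. The case $\alpha>\Delta/C$ remains open.

\subsection{Our Techniques}

Stacking dynamic algorithms multiplies their recourse, so we can afford only a constant number of stages. This rules out the usual recursive halving of the degrees. We use three ideas instead.

\medskip\noindent\textbf{Steering Vizing chains.}
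For small $\Delta$ we use multi-step Vizing chains~\cite{GrP,Ber,Chr23}, which repeatedly cut a long alternating path and restart at the cut. Fast algorithms choose the cut at random. We observe that the graph of all possible steps has small arboricity. A dynamic decomposition of this auxiliary graph then tells us where to cut.

\medskip\noindent\textbf{Splitting with one potential.}
To reduce the degree, we distribute the edges among many groups, arranged in a binary tree. An edge may move to a neighboring group if this lowers a single quadratic potential. All moves are charged to that potential, so no recourse is multiplied. At a local optimum, a growth argument shows that every node is balanced. Growth arguments of this kind are known for two-way splittings and for orientations~\cite{GS,SW}.

\medskip\noindent\textbf{Splitting without loss.}
To color with $\Delta$ colors, we partition the graph into forests while dividing every large degree \emph{exactly} according to the palettes. (Zhou and Nishizeki~\cite{ZN} used lossless partitions of sparse graphs in the static setting.) We start from an approximate partition and let certain edges choose between two prescribed parts. Each node cancels its own errors by routing them through a fixed network on the parts, either an expander or a counting network. Moving an edge disturbs its lower endpoint in the decomposition. That endpoint compensates by moving one lower edge between the \emph{same} two parts. Hence the repairs follow a single descending chain, like the recoloring chains of~\cite{BCPS,CRV}.

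\subsection{Roadmap}

Section~\ref{sec:prelim} fixes notation and basic tools. Section~\ref{sec:warm} gives a warmup algorithm for small $\Delta$, and Section~\ref{sec:split} extends it to Theorem~\ref{thm:general}. Section~\ref{sec:small} gives the optimal coloring for small $\alpha$. Section~\ref{sec:full} removes that restriction and proves the remaining results. Appendix~\ref{app:ds} describes the data structures.

\section{Preliminaries}\label{sec:prelim}

\subsection{The Dynamic Setting}

The graph starts with no edges, and we allow $\tilde O(n)$ preprocessing time. An amortized bound of $f$ means that any $T$ updates cost $O(Tf)$ in total. All algorithms below are deterministic.

Our algorithms consist of a constant number of stages, each of which maintains auxiliary graphs for the next. A stage finishes its update and then passes on its net changes, \emph{deletions first}. Every intermediate graph is thus a subgraph of the old or the new one, so bounds on degrees and arboricity hold throughout. The amortized costs of the stages multiply. Auxiliary graphs have $n^{O(1)}$ nodes, and we store only those that are not isolated.

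\subsection{Notation}

We write $\Gamma(u)$ for the set of neighbors of $u$, and $\Gamma[u]=\Gamma(u)\cup\{u\}$. Partial colorings are always proper. A color is \emph{missing} at $u$ if no edge incident on $u$ has it. For integers $s\ge0$ and $A\in[R]$, let
\[
\sigma_{R,A}(s)=\lceil(s-A+1)/R\rceil
\]
be the number of elements of $[s]$ congruent to $A$ modulo $R$. Note that $\sum_A\sigma_{R,A}(s)=s$.

\subsection{Graph Decompositions}

We use the following result of Bhattacharya, Henzinger, Nanongkai and Tsourakakis. It describes their $(7/2,3a,L)$-decomposition; see also~\cite[Section~2.3 and Appendix~B.2]{BCPS}.

\begin{proposition}[\cite{BHNT}]\label{prop:levels}
For any $a\ge1$, one can maintain levels $\ell:V\to[L]$ in a dynamic graph, where $L=O(\log n)$, together with the sets $N^+(u)=\{uv\in E:\ell(v)\ge\ell(u)\}$, in $\tilde O(1)$ amortized update time. Every node $u$ with $\ell(u)<L$ has $|N^+(u)|\le11a$. Whenever the arboricity is at most $a$, no node has level $L$.
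\end{proposition}

\noindent\textbf{Ranks.}
Suppose that each edge of an auxiliary graph is charged to one of its endpoints, and no node is charged more than $D$ times. Then a set $S$ spans at most $D|S|$ edges, so the arboricity is at most $2D$. We apply Proposition~\ref{prop:levels} with $a=2D$ and call the levels \emph{ranks}. Every node has at most $22D$ neighbors whose rank is at least its own.

\begin{definition}
A dynamic graph is \emph{$d$-layered} if each edge, when inserted, is marked \emph{up} or \emph{down} at each endpoint, and the following hold at all times. Every node has at most $d$ up edges, and there is a function $\ell:V\to[L]$ such that an edge $uv$ is up at $u$ exactly when $\ell(v)\ge\ell(u)$. If $uv$ is down at $v$, then $v$ is its \emph{head} and $u$ is its \emph{tail}. An edge that is up at both endpoints is \emph{flat}.
\end{definition}

By Proposition~\ref{prop:levels}, a dynamic graph of arboricity at most $\alpha$ can be presented as an $11\alpha$-layered graph with $\tilde O(1)$ amortized overhead: we delete and reinsert the edges whose marks change. Subgraphs inherit the marks. The next two lemmas are variants of the chain argument of~\cite{BCPS,CRV}.

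\begin{lemma}\label{lem:cap}
Let $F$ be a layered graph in which each edge must take one of two options, and each node has an integer capacity for each option. The graph and the capacities change in batches. Suppose that after each batch, at every node $v$,
\begin{enumerate}
\item the two capacities sum to at least $\deg_F(v)$, and
\item each capacity is at least the number of up edges of $v$ in $F$.
\end{enumerate}
Then we can maintain an assignment of options that respects all capacities, in $\tilde O(1)$ time per edge update and per unit change of a capacity.
\end{lemma}

\begin{proof}
After a batch, unassign one edge for each unit by which a capacity is exceeded. Then handle each unassigned edge $e$ as follows. If $e$ has a head, give $e$ an option with spare capacity there, which exists by (1). If $e$ is flat, give it either option. Suppose that an endpoint $w$ now exceeds its capacity. Then $e$ is up at $w$, and by (2) some edge with the same option is down at $w$. Unassign one such edge at each such endpoint, and handle these edges in the same way.

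A displaced edge has a head, so it displaces at most one further edge, whose head lies on a lower level. Hence the process started by $e$ ends after $O(L)$ steps.
\end{proof}

\begin{lemma}\label{lem:forest}
In a $1$-layered graph, we can maintain an edge coloring with $\chi(uv)\le\max\{\deg(u),\deg(v)\}$ for all edges $uv$, in $\tilde O(1)$ time per update.
\end{lemma}

\begin{proof}
We keep color $1$ on flat edges, and on every other edge a color no larger than the degree of its head. To color an edge with a head, take the smallest color missing at the head. A conflict can occur only at an endpoint $w$ where the newly colored edge is up. As $w$ has only one up edge, the conflicting edge has head $w$. We uncolor it and continue, for $O(L)$ steps as before. After a deletion at $v$, only a down edge of $v$ with color $\deg(v)+1$ can violate the invariant at $v$. We uncolor that edge and color it again.
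\end{proof}

\section{A Warmup Dynamic Algorithm (for Small $\Delta$)}\label{sec:warm}

In this section we use $q=\Delta+1\ge2$ colors. Set $D=q^3$ and $\lambda=20LD^2$.

\subsection{Algorithm Description}

Fix a partial coloring. For a set $P$ of two colors, the edges with colors in $P$, called \emph{$P$-edges}, form paths and cycles. If a node $z$ has at most one $P$-edge, the \emph{$P$-ray from $z$} is its path, traversed from $z$; it may have no edges. The \emph{front} of a ray is the subpath formed by its first $\lambda$ edges, or the whole ray if it is shorter.

Let $\Out(x)$ consist of $x$ and all nodes on fronts of rays that start in $\Gamma(x)$. Every node misses a color, so $\Gamma[x]\subseteq\Out(x)$. Let $\In(S)=\{x:\Out(x)\cap S\ne\varnothing\}$. A node lies on at most two rays for each $P$, and hence
\begin{equation}\label{eq:in}
|\In(S)|\le\bigl(1+q(q-1)\Delta\bigr)|S|\le D|S| .
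\end{equation}
We maintain the graph $K$ that joins each $x$ to the other nodes $u$ of $\Out(x)$. Charging each such edge to $u$, we obtain ranks $\rho$ such that at most $22D$ nodes of $\Out(x)\setminus\{x\}$ have rank at least $\rho(x)$.

Let $xy$ be an uncolored edge, and let $Q$ be either empty or a set of two colors. A $P$-ray from $z\in\Gamma(x)$ is \emph{admissible} for $(x,y,Q)$ if $P\cap Q=\varnothing$, or if $P=Q$ and $z\ne y$. The triple $(x,y,Q)$ is \emph{ready} if:
\begin{enumerate}
\item[(R1)] each of $x$ and $y$ misses a color outside $Q$;
\item[(R2)] if $Q\ne\varnothing$, then $x$ misses a color of $Q$, and $x$ is not on the front of any admissible $Q$-ray.
\end{enumerate}
The following is a version of the fan lemmas of Greb\'ik and Pikhurko~\cite{GrP} and Bernshteyn~\cite{Ber}.

\begin{lemma}\label{lem:fan}
If $(x,y,Q)$ is ready, then in $\poly(\lambda)$ time we can either color $xy$ by recoloring some edges, or find an admissible $P$-ray whose front $z_0\dots z_\lambda$ has $\lambda$ edges, avoids $x$, and has the following property. For every $p\in[\lambda]$, after uncoloring $z_{p-1}z_p$ and swapping the colors of $P$ along $z_0\dots z_{p-1}$, we can color $xy$ by recoloring only edges incident on $x$. We call this whole operation a \emph{cut at $p$}.
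\end{lemma}

\begin{proof}
Let $y_0=y$, and let $c_0\notin Q$ be missing at $y_0$. Given $y_k$ and $c_k$, stop if $c_k$ is missing at $x$, lies in $Q$, or equals an earlier $c_j$. Otherwise, let $xy_{k+1}$ be the edge of color $c_k$, and let $c_{k+1}$ be missing at $y_{k+1}$. The nodes $y_i$ are distinct, so we stop at some $k<\Delta$. The colors $c_0,\dots,c_{k-1}$ are distinct, present at $x$, and outside $Q$.

To \emph{rotate up to $m$ with $c$} means to give $xy_i$ the color $c_i$ for all $i<m$, and to give $xy_m$ the color $c$. If $c_k$ is missing at $x$, we rotate up to $k$ with $c_k$ and are done. Otherwise we choose a color $c$ missing at $x$, put $P=\{c,c_k\}$, and choose $m$ as follows.
\begin{itemize}
\item If $c_k\in Q$, take $c\in Q$ and $m=k$. Then $P=Q$ and $k\ge1$, so the $P$-ray from $y_k$ is admissible. Its front avoids $x$ by (R2).
\item If $c_k=c_j$ with $j<k$, take $c\notin Q$, so that $P\cap Q=\varnothing$. Each of $x,y_j,y_k$ has at most one $P$-edge. If the front of the $P$-ray from $y_j$ avoids $x$, take $m=j$. Otherwise that ray has ends $y_j$ and $x$, so the $P$-ray from $y_k$ avoids both nodes, and we take $m=k$.
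\end{itemize}
In each case, the $P$-ray from $y_m$ is admissible, and its front avoids $x$ and every $y_i$ with $i<m$ and $c_i\in P$. If the ray has fewer than $\lambda$ edges, swap its colors. Otherwise, for any $p\in[\lambda]$, uncolor its $p$-th edge and swap the colors before that edge. Now $c$ is missing at $y_m$, the edges at $x$ are unchanged, and $c_i$ is still missing at $y_i$ for $i<m$. So we can rotate up to $m$ with $c$.
\end{proof}

A deletion only requires updating $K$ and the ranks. To insert an edge $x_0y_0$, we add it uncolored, update $K$ and the ranks, and call the current partial coloring $\chi_0$. \emph{Until the insertion is finished, $\Out$, $\In$ and $\rho$ refer to $\chi_0$.} We set $Q_0=X_0=\varnothing$ and run the following round for $i=0,1,\dots$

\begin{enumerate}
\item Apply Lemma~\ref{lem:fan} to $(x_i,y_i,Q_i)$ in $\chi_i$. If it colors $x_iy_i$, update $K$ and the ranks, and stop. Otherwise it returns a pair $P$ and a front $z_0\dots z_\lambda$.
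\item Follow the $P$-ray from $z_0$ in $\chi_0$ for $2\lambda$ edges, or until it ends, and let $w$ be the node reached. Set $Y=X_i\cup\Gamma[x_i]\cup\{w\}$ and $X_{i+1}=Y\cup\{z_1,\dots,z_\lambda\}$.
\item Choose $p\in[\lambda-1]$ such that
\[
\text{(a) }\rho(z_p)<\rho(x_i),\qquad
\text{(b) }\Out(z_p)\cap Y=\varnothing,\qquad
\text{(c) }|\Out(z_p)\cap\In(X_{i+1})|<\lambda/2 .
\]
\item Cut at $p$ to obtain $\chi_{i+1}$, and set $(x_{i+1},y_{i+1},Q_{i+1})=(z_p,z_{p-1},P)$.
\end{enumerate}
Condition (a) ensures progress. Condition (b) keeps the next round away from earlier changes, and (c) ensures that (b) can be met again in the next round.

\begin{theorem}\label{thm:warm}
The warmup algorithm maintains a $(\Delta+1)$-edge coloring of a dynamic graph with maximum degree at most $\Delta$, in $\poly(\Delta,\log n)$ amortized update time.
\end{theorem}

\subsection{Analysis of the Warmup Algorithm}

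\begin{lemma}\label{lem:inv}
Every round can be carried out, and the following hold at the start of round $i$.
\begin{enumerate}
\item[(I1)] The only uncolored edge is $x_iy_i$, and $(x_i,y_i,Q_i)$ is ready.
\item[(I2)] $|X_i|\le2i\lambda$, and every edge on which $\chi_i$ and $\chi_0$ differ has both endpoints in $X_i$.
\item[(I3)] The front of every admissible ray of $\chi_i$ is an initial part of a ray of $\chi_0$ with the same color pair.
\item[(I4)] $|\Out(x_i)\cap\In(X_i)|<\lambda/2$.
\end{enumerate}
\end{lemma}

\begin{proof}
The statements are immediate for $i=0$. Assume them for $i$, and suppose that step 1 does not stop. Ranks have decreased in every earlier round, so $i+1\le L$. By (I3), step 2 is well defined and $z_0,\dots,z_\lambda\in\Out(x_i)$. Also $|X_{i+1}|\le|X_i|+q+1+\lambda\le2(i+1)\lambda$.

We first show that $p$ exists. At most $22D$ indices violate (a). An index violates (b) exactly when $z_p\in\In(Y)$. By (I4) and~\eqref{eq:in}, fewer than $\lambda/2+(q+1)D$ indices do so. Applying~\eqref{eq:in} twice, there are at most $D^2|X_{i+1}|\le2L\lambda D^2$ pairs $(x,u)$ with $u\in\Out(x)\cap\In(X_{i+1})$. So at most $4LD^2$ indices violate (c). Since $D\ge8$, the total is less than $\lambda/2+8LD^2<\lambda-1$.

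We now check the statements for $i+1$. Statement (I2) holds by construction, and (I4) is (c).

For (I3), consider an admissible $P'$-ray of $\chi_{i+1}$, starting at $z\in\Gamma(z_p)$. Either $P'=P$ or $P'\cap P=\varnothing$, so the swap preserves the set of $P'$-edges. Thus a node outside $Y$ has the same $P'$-edges in $\chi_{i+1}$ as in $\chi_0$, except that $z_{p-1}z_p$ is absent if $P'=P$. By (b) we have $z\notin Y$, and if $P'=P$ then $z$ is not an endpoint of the absent edge. So $z$ also starts a $P'$-ray in $\chi_0$. The front of that ray lies in $\Out(z_p)$ and therefore avoids $Y$. Hence the ray in $\chi_{i+1}$ follows this front, possibly ending earlier. This proves (I3).

For (I1), note that $z_{p-1},z_p\notin\Gamma[x_i]$ by (b). Thus $2\le p\le\lambda-1$, and in $\chi_i$ both nodes see both colors of $P$. Each of them therefore misses a color outside $P$, and still does after the cut. This gives (R1). Moreover, $z_p$ now misses the former color of $z_{p-1}z_p$. Finally, suppose that $z_p$ is on the front of an admissible $P$-ray from $z$. By (I3) for $i+1$, the node $z$ is an end of the path of $P$-edges through $z_p$ in $\chi_0$, at most $\lambda$ edges from $z_p$. That path is the $P$-ray from $z_0$, so $z\in\{z_0,w\}\subseteq Y$. This contradicts (b), and (R2) follows.
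\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:warm}]
By Lemma~\ref{lem:inv} and (a), an insertion ends with a complete coloring after at most $L$ rounds. We can compute $\Out(u)$ and $\In(\{u\})$ in $\poly(\lambda)$ time by following two-colored paths for $\lambda$ steps. So the rounds take $\poly(\lambda)$ time in the worst case. Let $S$ be the set of endpoints of the edges that are inserted, deleted or recolored. Only nodes $x\in\In(S)$ can have a new set $\Out(x)$. We recompute these sets, which causes $\poly(\lambda)$ updates to $K$. Proposition~\ref{prop:levels} completes the proof.
\end{proof}

\section{Dynamic Degree Splitting}\label{sec:split}

Fix $\eta\in(0,1)$, and let $B=B(\eta)=\lceil c_1\eta^{-2}\log^3n\rceil$ for a sufficiently large constant $c_1$. Given an integer $1\le N\le n$, we partition the edges of a dynamic graph into $N$ \emph{groups}. The \emph{load} $x_t(v)$ is the number of edges at $v$ in group $t$.

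\subsection{Algorithm Description}

Assume first that all degrees are at most $NB$. Arrange the groups in a binary tree, in which each $t\ge2$ is adjacent to $\lfloor t/2\rfloor$. To \emph{place} an edge $uv$, add it to a group $t$ with $x_t(u)+x_t(v)\le2B$. Such a group exists by averaging. An inserted edge is placed, and a deleted edge is removed from its group. We then apply the following rules until neither applies, always giving priority to the first.
\begin{enumerate}
\item If $x_t(v)>3B$, remove an edge at $v$ from group $t$ and place it again.
\item If $uv$ is in group $t$ and an adjacent group $t'$ has $x_t(u)+x_t(v)>x_{t'}(u)+x_{t'}(v)+2$, move $uv$ to $t'$.
\end{enumerate}

For arbitrary degrees, divide the edges at each node among \emph{copies} of that node, each of degree exactly $NB$ except for the last, and run the algorithm on the copies. When a copy other than the last loses an edge, refill it with an edge from the last copy. An update thus causes $O(1)$ updates on the copies.

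\begin{theorem}\label{thm:split}
The splitting algorithm has $\tilde O(B^2)$ amortized update time. After each update, every node $v$ and group $t$ satisfy
\[
|x_t(v)-\deg(v)/N|\le\eta\,(\deg(v)/N+B).
\]
\end{theorem}

\subsection{Analysis of the Splitting Algorithm}

The next two lemmas concern the graph on the copies.

\begin{lemma}\label{lem:splittime}
Any $T$ updates take $\tilde O(TB^2)$ time.
\end{lemma}

\begin{proof}
Let $\Phi=\sum_{v,t}\binom{x_t(v)}2$. Placing an edge raises $\Phi$ by at most $2B$, and a deletion does not raise it. In rule 1, the removal lowers $\Phi$ by at least $3B$. Rule 2 changes $\Phi$ by $x_{t'}(u)+x_{t'}(v)-x_t(u)-x_t(v)+2<0$. So each application of a rule lowers $\Phi$ by at least one, and there are at most $2BT$ applications.

Placing an edge results in loads of at most $2B+1$ in its group at its endpoints, and rule 2 is used only when all loads are at most $3B$. So no load ever exceeds $3B+1$. When $x_t(v)$ changes, we need to recheck only the $O(B)$ edges at $v$ in group $t$ and its at most three adjacent groups. Each check and each placement takes $\tilde O(1)$ time (Appendix~\ref{app:ds}).
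\end{proof}

\begin{lemma}\label{lem:balance}
If neither rule applies, then $|x_t(v)-x_{t'}(v)|\le\eta B$ for all $v,t,t'$.
\end{lemma}

\begin{proof}
First let $t$ and $t'$ be adjacent, and write $\delta(v)=x_t(v)-x_{t'}(v)$. Since rule 2 does not apply, every edge $uv$ in group $t$ has $\delta(u)+\delta(v)\le2$, and every edge $uv$ in group $t'$ has $\delta(u)+\delta(v)\ge-2$.

At a node with $\delta(v)\ne0$, call the group with the larger load \emph{major} and the other one \emph{minor}. For $j\ge1$, let $S_j=\{v:|\delta(v)|\ge j\}$, and let $M_j$ be the sum of the major loads over $S_j$. Suppose that $v\in S_{j+2}$ and that $uv$ is in the major group of $v$. By the inequalities above, $u\in S_j$ and $uv$ is in the minor group of $u$. So $M_{j+2}$ is at most the sum of the minor loads over $S_j$. At each node of $S_j$, the major load is at most $3B$ and exceeds the minor load by at least $j$. Therefore
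\[
M_{j+2}\le e^{-j/(3B)}M_j .
\]
As $M_2\le2|E|\le n^2$, we get $M_{2k+2}\le n^2e^{-k(k+1)/(3B)}$. This is less than one for $k=\lceil\sqrt{6B\ln n}\,\rceil$. Hence $|\delta(v)|=O(\sqrt{B\log n})$ for all $v$.

Any two groups are at distance $O(\log n)$ in the tree. Their loads at $v$ thus differ by $O(\sqrt{B\log^3n})$, which is at most $\eta B$ by the choice of $c_1$.
\end{proof}

A node $v$ has at most $\deg(v)/(NB)+1$ copies. By Lemma~\ref{lem:balance}, every load of a copy is within $\eta B$ of the average load of that copy. Summing over the copies and using Lemma~\ref{lem:splittime} proves Theorem~\ref{thm:split}.

\begin{proof}[Proof of Theorem~\ref{thm:general}]
Let $\eta=\epsilon/3$. If $\Delta<B$, use Theorem~\ref{thm:warm}. Otherwise, split the graph into $N=\lfloor\Delta/B\rfloor$ groups. As $B\le\Delta/N<2B$, each group has maximum degree at most $\Delta'=\lfloor(1+2\eta)\Delta/N\rfloor=O(B)$. Color each group by Theorem~\ref{thm:warm} with its own palette. The update time is $\poly(B)$, and the number of colors is $N(\Delta'+1)\le(1+2\eta)\Delta+\Delta/B\le(1+\epsilon)\Delta$.
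\end{proof}

\section{An Optimal Coloring (for Small $\alpha$)}\label{sec:small}

We now color a $d$-layered graph $G$ with update time polynomial in $d$. We partition $G$ into $1$-layered graphs and apply Lemma~\ref{lem:forest} to each. The construction relies on a special case, in which nodes of high degree are never adjacent.

\begin{lemma}\label{lem:unbal}
Let $R\ge25d$. Consider a dynamic simple graph whose nodes are designated \emph{small} or \emph{large}. Suppose that small nodes have degree at most $d$, large nodes have degree at most $R$, and no two large nodes are adjacent. Then we can maintain an $R$-edge coloring in $\poly(R,\log n)$ amortized update time.
\end{lemma}

\begin{proof}
For a color $t$, let $m_t(w)$ be the node joined to $w$ by an edge of color $t$, if there is one. For every large node $v$ and every neighbor $w$ for which $m_t(w)$ exists and differs from $v$, put an edge between $v$ and $m_t(w)$ in a graph $K_t$. Charge it to $m_t(w)$. This node determines $w$, which is small, so it is charged at most $d$ times. We maintain ranks $\rho_t$ in each $K_t$. Inserting, deleting or recoloring an edge changes $O(d)$ edges of these graphs.

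Deletions need no recoloring. Let $w_0v_0$ be a new uncolored edge with $w_0$ small, and let $t$ be missing at $v_0$. Update the auxiliary graphs, and let $m_t$ and $\rho_t$ keep their present values during the following walk.

At step $i$, the only uncolored edge is $w_iv_i$, the node $w_i$ is small, and $t$ is missing at $v_i$. If some color is missing at both endpoints, use it and stop. Otherwise $v_i$ has more than $24d$ colored edges, so it is large. Choose a colored edge $wv_i$ such that
\begin{itemize}
\item its color is missing at $w_i$, and
\item either $m_t(w)$ is undefined or $\rho_t(m_t(w))<\rho_t(v_i)$.
\end{itemize}
The first condition excludes at most $d-1$ edges. As $m_t$ is injective, the second excludes at most $22d+1$. So the edge exists. Give its color to $w_iv_i$, and give it the color $t$. If $m_t(w)$ is undefined, stop. Otherwise set $w_{i+1}=w$ and $v_{i+1}=m_t(w)$, and uncolor $w_{i+1}v_{i+1}$.

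This step is valid provided that $m_t(w)$ still describes the edge of color $t$ at $w$. The only small nodes at which that edge has changed are $w_1,\dots,w_i$. Their values under $m_t$ are $v_1,\dots,v_i$, which have rank at least $\rho_t(v_i)$. So $w$ is not among them. The ranks decrease, so the walk has $O(\log n)$ steps. We then update the graphs $K_t$ and their ranks.
\end{proof}

\subsection{Algorithm Description}

Let $R$ be the smallest perfect square with $R\ge25d$. Fix a loopless multigraph $H$ on $[R]$, with maximum degree at most an absolute constant $\kappa$, in which at least $2|S|$ edges leave every set $S$ with $|S|\le R/2$. Such a graph is obtained from the explicit constant-degree expanders on $\mathbb Z_{\sqrt R}\times\mathbb Z_{\sqrt R}$ of Margulis and of Gabber and Galil~\cite{GG}, by deleting loops and repeating each edge a constant number of times.

We call the nodes of $H$ \emph{homes} and its edges \emph{hubs}. There will be one part of $G$ for each home and one for each hub. The algorithm has four stages.

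\medskip\noindent\textbf{Stage 1: Homes.}
Divide the down edges of each node $v$ into numbered \emph{bundles} of $R$ edges, all full except possibly the last. Refill them after deletions as in Section~\ref{sec:split}. Replace $v$ by one small node holding its up edges and one large node for each bundle. Every edge is up at some endpoint, so Lemma~\ref{lem:unbal} applies. The color it gives to an edge is the \emph{home} of that edge. Let $x_A(v)$ be the number of edges at $v$ with home $A$. Then:
\begin{enumerate}
\item[(F1)] The up edges of $v$ have distinct homes, and $|x_A(v)-\sigma_{R,A}(\deg(v))|\le2$ for all $A$.
\end{enumerate}
Indeed, a full bundle has exactly one edge with each home. So if $v$ has $k$ full bundles, both $x_A(v)$ and $\sigma_{R,A}(\deg(v))$ lie in $[k,k+2]$.

\medskip\noindent\textbf{Stage 2: Flexible edges.}
Call $v$ \emph{heavy} if it has at least $200\kappa$ full bundles, and \emph{light} otherwise. For each heavy $v$ and home $A$, take the edges with home $A$ in the first $200\kappa$ bundles of $v$. Divide them into $4\kappa$ \emph{packets} of $50$ edges, and give each hub incident on $A$ four packets of its own.

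For a hub $h=AA'$, form a bipartite graph from the edges in its packets. The large nodes are the packets, and the small nodes are the tails. By (F1), a tail has degree at most $2$. Color this graph by Lemma~\ref{lem:unbal} with parameters $2$ and $50$. Let $F_{A,h}$ be the set of its edges that have home $A$ and get color $1$. These sets are pairwise disjoint, and each packet of $h$ has exactly one edge of color $1$. Hence:
\begin{enumerate}
\item[(F2)] In $F_{A,h}$, a heavy node has exactly four down edges and a light node has none. Every node has at most one up edge in $F_{A,h}\cup F_{A',h}$.
\end{enumerate}

\medskip\noindent\textbf{Stage 3: Exact balancing.}
For a heavy node $v$, let $b_A=x_A(v)-\sigma_{R,A}(\deg(v))$. These numbers sum to zero, so (F1) gives $|\sum_{A\in S}b_A|\le2\min\{|S|,R-|S|\}$ for every $S\subseteq[R]$. This is at most the number of hubs leaving $S$. By the max-flow min-cut theorem, there are values $f_v(A,h)\in\{-1,0,1\}$ with
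\[
f_v(A,h)=-f_v(A',h)\ \text{ for every hub }h=AA',\qquad
\sum_{h\ni A}f_v(A,h)=b_A\ \text{ for every home }A .
\]
Apply Lemma~\ref{lem:cap} to each $F_{A,h}$, with options $h$ and $A$. A heavy node $v$ has capacity $2+f_v(A,h)$ for $h$, and capacity $\deg_{F_{A,h}}(v)-2-f_v(A,h)$ for $A$. A light node has capacity $1$ for both. By (F2), the hypotheses of the lemma hold. Let $E_h$ be the set of edges that take option $h$, and let $E_A$ be the set of edges with home $A$ that lie in no $E_h$.

\medskip\noindent\textbf{Stage 4: Colors.}
Home $A$ starts with the positive integers congruent to $A$ modulo $R$. It donates the smallest $2\deg_H(A)$ of them, two to each incident hub. We color each $E_A$ and $E_h$ by Lemma~\ref{lem:forest}, reading color $i$ as the $i$-th smallest integer held by that home or hub.

\begin{theorem}\label{thm:small}
For an absolute constant $C_0$, this algorithm maintains an edge coloring of a $d$-layered graph with $\chi(uv)\le\max\{\deg(u),\deg(v),C_0d\}$ for all edges $uv$, in $\poly(d,\log n)$ amortized update time.
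\end{theorem}

\subsection{Analysis of the Algorithm}

\begin{lemma}\label{lem:parts}
Every $E_A$ and $E_h$ is $1$-layered, and every $E_h$ has maximum degree at most $4$. The degree of a node $v$ in $E_A$ is exactly $\sigma_{R,A}(\deg(v))-2\deg_H(A)$ if $v$ is heavy, and at most $200\kappa+1$ if $v$ is light.
\end{lemma}

\begin{proof}
The parts are $1$-layered by (F1) and (F2). A light node $v$ has at most one edge in $E_h$, and at most $x_A(v)\le200\kappa+1$ edges in $E_A$. At a heavy node $v$, the two capacities in $F_{A,h}$ sum to its degree there, so both are met exactly. For $h=AA'$, its degree in $E_h$ is therefore $4+f_v(A,h)+f_v(A',h)=4$. Its degree in $E_A$ is
\[
x_A(v)-\sum_{h\ni A}\bigl(2+f_v(A,h)\bigr)=\sigma_{R,A}(\deg(v))-2\deg_H(A).\qedhere
\]
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:small}]
The parts have disjoint palettes, and by Lemma~\ref{lem:parts} the four colors of a hub suffice for its part. So the coloring is proper. The colors of the hubs are at most $2\kappa R$. An edge of $E_A$ receives the $(2\deg_H(A)+i)$-th positive integer congruent to $A$, where $i\le\deg_{E_A}(v)$ for one of its endpoints $v$. By Lemma~\ref{lem:parts}, this integer is at most $\deg(v)$ if $v$ is heavy, and at most $(202\kappa+1)R$ if $v$ is light. As $R=O(d)$, the bound on the colors follows.

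Stage 1 makes $\poly(d,\log n)$ amortized changes per update. The packets and the flow of a node depend only on its first $200\kappa$ bundles and the $R$ numbers $x_A(v)$. After each change at $v$, we recompute them from scratch in $\poly(d,\log n)$ time. This alters $O(R)$ packet edges, and $O(R)$ capacities of constant size. Each change to a set $F_{A,h}$ alters $O(1)$ further capacities. Lemmas~\ref{lem:unbal}, \ref{lem:cap} and~\ref{lem:forest} then each contribute a factor of $\poly(d,\log n)$.
\end{proof}

\section{The Dynamic Algorithm}\label{sec:full}

It remains to remove the dependence on $d$ from the update time. We split a $d$-layered graph, where $d\le n$, into $\tilde O(1)$-layered graphs without losing any colors. A node can no longer afford to recompute a flow, so we replace the expander by the bitonic counting network of Aspnes, Herlihy and Shavit.

\begin{proposition}[\cite{AHS}]\label{prop:count}
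Let $R\ge2$ be a power of two, and let $k=\binom{1+\log_2R}{2}$. One can construct, in $O(R\poly(\log R))$ time, a sequence of $k$ perfect matchings on $[R]$, whose ordered pairs are called \emph{balancers}, with the following property. Start with any nonnegative integers $z_1,\dots,z_R$ of sum $s$, and process the matchings in order. Each balancer $(A,A')$ replaces $(z_A,z_{A'})$ by $(\lceil(z_A+z_{A'})/2\rceil,\lfloor(z_A+z_{A'})/2\rfloor)$. At the end, $z_A=\sigma_{R,A}(s)$ for every $A$.
\end{proposition}

\subsection{Algorithm Description}

Let $\eta=1/(24\lceil\log_2(2n)\rceil^2)$, and let $B=B(\eta)$ be the parameter of Section~\ref{sec:split} for graphs on $2n$ nodes. Note that $\eta B\ge1$. If $d<B$, we set $R=1$ and $G_1=G$. Otherwise, let $R\ge2$ be the largest power of two for which the number $N=kR/2$ of balancers is at most $d/B$. Doubling $R$ multiplies $N$ by at most $6$, and $R\le2n$. Thus
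\begin{equation}\label{eq:par}
B\le d/N<6B\qquad\text{and}\qquad k\eta\le1/24 .
\end{equation}

\noindent\textbf{Stage 1: Groups.}
Replace each node by two nodes, one for its up edges and one for its down edges. Apply Theorem~\ref{thm:split}, with one group $F_\tau$ for each balancer $\tau$. For every original node $v$ we get
\begin{equation}\label{eq:load}
|\deg_{F_\tau}(v)-\deg(v)/N|\le\eta\,(\deg(v)/N+2B),
\end{equation}
and $v$ has at most $(1+\eta)d/N+\eta B\le2d/N$ up edges in $F_\tau$.

\medskip\noindent\textbf{Stage 2: Capacities.}
Each node $v$ runs its own copy of the network. Let $s(v)=\max\{\deg(v),8d\}$, and pad the loads to
\[
\hat x_\tau=\deg_{F_\tau}(v)+\sigma_{N,\tau}\bigl(s(v)-\deg(v)\bigr),
\]
where the balancers are numbered by $[N]$. The padded loads sum to $s(v)$. Each balancer $\tau=(A,A')$ gives a \emph{share} of $\lceil\hat x_\tau/2\rceil$ to $A$ and a share of $\lfloor\hat x_\tau/2\rfloor$ to $A'$. The input $z_A$ of the network is the sum of the $k$ shares given to $A$. For $A\in\tau$, define the capacity $c_v(\tau,A)$ as the share that $\tau$ gives to $A$, plus the signed change that $\tau$ makes to $z_A$ when the network is run.

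\medskip\noindent\textbf{Stage 3: Parts.}
For each $\tau=(A,A')$, apply Lemma~\ref{lem:cap} to $F_\tau$, with options $A$ and $A'$ and these capacities. Let $G_A$ consist of all edges that take option $A$.

\begin{theorem}\label{thm:exactsplit}
This algorithm maintains a partition of a $d$-layered graph into $G_1,\dots,G_R$ in $\tilde O(1)$ amortized update time. Each $G_A$ is $d'$-layered, where $d'=\lfloor4d/R\rfloor=\tilde O(1)$, and $\deg_{G_A}(v)\le\sigma_{R,A}(\max\{\deg(v),8d\})$ for every node $v$.
\end{theorem}

\subsection{Analysis of the Dynamic Algorithm}

Theorem~\ref{thm:exactsplit} is trivial if $R=1$, so assume that $R\ge2$.

\begin{lemma}\label{lem:capvalid}
The capacities satisfy the hypotheses of Lemma~\ref{lem:cap}, and $\sum_{\tau\ni A}c_v(\tau,A)=\sigma_{R,A}(s(v))$ for all $v$ and $A$.
\end{lemma}

\begin{proof}
A balancer preserves the sum of its two values, so the two capacities for $\tau$ sum to $\hat x_\tau\ge\deg_{F_\tau}(v)$. The sum $\sum_{\tau\ni A}c_v(\tau,A)$ is the input $z_A$ plus all changes made to it. By Proposition~\ref{prop:count}, it equals $\sigma_{R,A}(s(v))$.

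It remains to bound each capacity from below. Let $\mu=s(v)/N$, so that $\mu\ge8d/N\ge8B$. By~\eqref{eq:load},
\[
|\hat x_\tau-\mu|\le\eta\mu+2\eta B+1\le2\eta\mu .
\]
So each share is within $\eta\mu+1/2\le2\eta\mu$ of $\mu/2$, and each input is within $2k\eta\mu$ of $k\mu/2$. The outputs of a balancer lie between its inputs, so all values stay in this range. Hence no balancer changes a value by more than $4k\eta\mu$. Using~\eqref{eq:par},
\[
c_v(\tau,A)\ge\mu/2-2\eta\mu-4k\eta\mu\ge\mu/4\ge2d/N .
\]
This is at least the number of up edges of $v$ in $F_\tau$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:exactsplit}]
The degree bound follows from Lemma~\ref{lem:capvalid}. The edges of $G_A$ come from $k$ groups, so a node has at most $2kd/N=4d/R$ up edges in $G_A$. By~\eqref{eq:par}, this is less than $12kB=\tilde O(1)$.

By Theorem~\ref{thm:split}, an update causes $\tilde O(1)$ amortized unit changes to the padded loads. Each of them changes one share, and hence one input, by one. If one input of a balancer changes by one, then exactly one of its outputs changes, also by one. So the change follows a single path through the network, and it alters the capacities by $O(k)$ in total. Lemma~\ref{lem:cap} now gives the time bound.
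\end{proof}

\subsection{Proofs of the Main Results}

\begin{proof}[Proof of Theorem~\ref{thm:exact}]
Present $G$ as a $d$-layered graph with $d=\min\{11\alpha,n\}$, and apply Theorem~\ref{thm:exactsplit}. Color each $G_A$ by Theorem~\ref{thm:small}, and read its color $i$ as $(i-1)R+A$. The result is proper, and the amortized update time is $\poly(d',\log n)=\tilde O(1)$.

Consider an edge of $G_A$ with color $i$. If $i\le C_0d'$, its final color is at most $4C_0d$. Otherwise $i\le\deg_{G_A}(v)$ for an endpoint $v$, and by Theorem~\ref{thm:exactsplit} its final color is at most $\max\{\deg(v),8d\}$. So we may take $C=11\max\{8,4C_0\}$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:main}]
If $\Delta\ge C\alpha$, Theorem~\ref{thm:exact} uses at most $\Delta$ colors. Otherwise, Theorem~\ref{thm:general} with parameter $\epsilon/C$ uses at most $\Delta+\lceil\epsilon\Delta/C\rceil\le\Delta+\lceil\epsilon\alpha\rceil$ colors.
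\end{proof}

\begin{proof}[Proof of Corollary~\ref{cor:adaptive}]
Track $\Delta_t$, and run Proposition~\ref{prop:levels} for every power of two $a\le2n$. When the graph has an edge, let $a_t$ be the least $a$ for which level $L$ is empty. Then $a_t<2\alpha_t$. Also $\alpha_t\le11a_t$, because the graph is $11a_t$-degenerate.

Let $\delta=\epsilon/(66C)$. Keep an instance of Theorem~\ref{thm:exact} for each arboricity bound $11a$. Also keep an instance of Theorem~\ref{thm:general}, with parameter $\delta$, for each degree bound $\lfloor(1+\delta)^i\rfloor\le2n$.

If $\Delta_t\ge11Ca_t$, point to the instance with arboricity bound $11a_t$, which uses $\Delta_t$ colors. This case includes all times with $\Delta_t\ge22C\alpha_t$. Otherwise $\Delta_t<22C\alpha_t$, and we point to the instance with the smallest degree bound $\Delta'\ge\Delta_t$. Since $\Delta'\le(1+\delta)\Delta_t$, the number of colors is at most
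\[
\lceil(1+\delta)\Delta'\rceil\le\Delta_t+\lceil3\delta\Delta_t\rceil\le\Delta_t+\lceil\epsilon\alpha_t\rceil .
\]
Every instance buffers the net changes that it has not yet seen. After each update, only the indicated instance processes its buffer, deletions first. Thus no instance ever sees a graph that violates its bound, and each processes at most $T$ updates in a sequence of length $T$.
\end{proof}

\appendix
\section{Data Structures}\label{app:ds}

All sets and maps are balanced search trees with subtree sizes, so lookups, updates and range counts take $O(\log n)$ time. An auxiliary edge that arises in several ways is stored once, with a counter. During an insertion in Section~\ref{sec:warm} or Lemma~\ref{lem:unbal}, we record color changes separately, so that the initial coloring remains readable.

\medskip\noindent\textbf{Finding groups and colors.}
We use a binary search as in~\cite{BCHN}. Each node keeps its edges ordered by group. To place $uv$, start with $I=[N]$ and repeatedly pass to a half of $I$ on which the average of $x_t(u)+x_t(v)$ is at most $2B$. This takes $O(\log n)$ range counts. Similarly, to find the smallest color missing at a node, pass to the lower half of the current interval unless all its colors are present. For Lemma~\ref{lem:cap}, each node keeps a counter and the set of its down edges for each option.

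\medskip\noindent\textbf{Applying the splitting rules.}
We keep the set of pairs $(v,t)$ with $x_t(v)>3B$, and the set of edges to which rule 2 applies. After each change of a load, we restore both sets by the $O(B)$ checks described in Lemma~\ref{lem:splittime}.

\medskip\noindent\textbf{The counting networks.}
All isolated nodes have the same padded loads, network values and capacities. We compute these defaults once, in $\tilde O(N)=\tilde O(n)$ preprocessing time. Each node stores only the entries that have been overwritten.

\end{document}
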